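# Dynamical spectral rigidity of nearly circular billiards in low regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an axially symmetric convex billiard table is dynamically spectrally rigid, among such tables, as soon as the logarithmic derivative of its radius of curvature has small total variation. This covers a $C^4$ neighbourhood of the disc, as well as tables that are not $C^3$, and the deformations need only be continuous. The theorem of De Simoi, Kaloshin and Wei required $C^8$ closeness and differentiable deformations. We show that each of these tables is in fact determined by the lengths of one symmetric orbit of each period. Far from the disc, connected isospectral families of symmetric tables with boundary of class $W^{4,1}$ are locally finite-dimensional.

## 1. Introduction

By a *table* we mean a bounded convex plane domain $\Omega$ whose boundary is $C^2$ and has positive curvature. Its *length spectrum* $\mathcal L(\Omega)$ collects the lengths of its periodic billiard orbits. For smooth tables these lengths govern the singularities of the wave trace [PS]. Recovering $\Omega$ from $\mathcal L(\Omega)$ is therefore the classical analogue of Kac's problem [K].

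The deformation version of the problem asks whether a table can change shape while $\mathcal L(\Omega)$ stays fixed. If this is impossible within a class of tables, the members of the class are called *dynamically spectrally rigid*. De Simoi, Kaloshin and Wei [DKW] proved that axially symmetric tables near the disc have this property.

Their theorem is stated with smoothness index $8$ and for $C^1$ families. The proof locates periodic orbits through Lazutkin's normal form [L], and it differentiates the remainders of that normal form. The notion of rigidity, however, makes sense for every $C^2$ table and every continuous family. This leaves open whether rigidity survives when the normal form is unavailable, for example when the derivative of the curvature has jumps. We show that it does.

### 1.1. Main results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $r(\theta)$ be the radius of curvature at the boundary point with outer normal $e^{i\theta}$. The function $r$ determines the table up to translation. Let $\mathcal S$ be the class of tables that are symmetric about the real axis and for which $r$ is Lipschitz and $r'$ has bounded variation. For such tables $r$ is even. Put
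$$
V(\Omega)=\operatorname{Var}_{\mathbb T}\,(\log r)',\qquad \mathcal S_\varepsilon=\{\Omega\in\mathcal S: V(\Omega)\le\varepsilon\}.
$$
The quantity $V$ is scale invariant and vanishes only on discs.

**Theorem 1.1 (Dynamical spectral rigidity).** *There is $\varepsilon>0$ with the following property. If $\{\Omega_\tau\}_{0\le\tau\le1}$ is a Hausdorff-continuous family in $\mathcal S_\varepsilon$ and $\mathcal L(\Omega_\tau)$ does not depend on $\tau$, then all $\Omega_\tau$ are translates of $\Omega_0$.*

The class $\mathcal S_\varepsilon$ contains every symmetric table sufficiently $C^4$-close to a disc. It also contains tables with piecewise linear $r$, whose boundaries are not $C^3$. The theorem gives new information even for analytic tables. For small $|a|$, the tables $r=1+an^{-2}\cos n\theta$, $n\ge2$, all lie in $\mathcal S_\varepsilon$, although for $a\neq0$ they are unbounded in $C^5$.

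Theorem 1.1 follows from a uniqueness theorem. For $q\ge2$, let $M_q(\Omega)$ be the largest perimeter of an inscribed convex $q$-gon that is symmetric about the real axis and whose rightmost side is vertical. Vertices are allowed to coincide.

**Theorem 1.2 (Determination by symmetric orbits).** *There is $\varepsilon>0$ such that, for every $\Omega\in\mathcal S_\varepsilon$, each $M_q(\Omega)$ belongs to $\mathcal L(\Omega)$. Two tables in $\mathcal S_\varepsilon$ with the same $M_q$ for all $q\ge2$ are translates of each other.*

A stability estimate is given in Theorem 4.2. For tables far from the disc we have the following result. Let $\mathcal S^1$ be the space of tables in $\mathcal S$ with $r\in W^{2,1}(\mathbb T)$, taken modulo translations, with the $W^{2,1}$ topology on $r$.

**Theorem 1.3 (Finite-dimensionality).** *Every $\Omega_*\in\mathcal S^1$ has a neighbourhood $\mathcal V$ and a continuous map $\mathcal V\to\mathbb R^N$, for some $N$, that is injective on each connected subset of $\mathcal V$ on which the length spectrum is constant.*

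We do not remove the symmetry assumption, and we do not prove that our regularity hypothesis is optimal.

**Question 1.4.** Does Theorem 1.1 hold for symmetric tables whose curvature is merely $C^1$-close, or uniformly close, to a constant?

### 1.2. Related results

The closest earlier work is [DKW]. We take three things from it: the use of one symmetric orbit of each period, the observation that a null length spectrum freezes continuously varying lengths, and the comparison with the operator of the disc in a weighted supremum norm.

The method of [DKW] was extended to Robin conditions by Hezari [H], and to dihedrally symmetric tables near an ellipse by Fierobe, Kaloshin and Sorrentino [FKS]. Huang and Kaloshin [HK] proved finite-dimensionality for integrable deformations. Hezari and Zelditch [HZ] showed that ellipses of small eccentricity are determined by their Laplace spectrum. These results all concern very smooth tables. Chen, Kaloshin and Zhang [CKZ] allow curvature jumps, but assume piecewise analyticity. To our knowledge, the smoothness required in [DKW] has not been lowered before.

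The leading asymptotics of longest inscribed polygons go back to McClure and Vitale [MV], and the full expansion for smooth tables to Marvizi and Melrose [MM]. Two devices below appear in recent work on smooth tables. The OpenAI preprint [O] defines the action for Lazutkin profiles that need not close up, and shows that its derivative is close to the identity on high modes. The rescaling of a short arc in Lemma 2.1 is the one used by Zhou [Z, §4.1].

### 1.3. Strategy and organization

The linearized functional of a $q$-periodic orbit detects the $q$-th Fourier mode only if the vertices are equally spaced up to a small fraction of one step. We obtain this from minimality, without a normal form. In the Lazutkin coordinate, an arc of parameter length $\ell$ exceeds its chord by approximately $\ell^3/24$. The accumulated error is controlled by $V(\Omega)$, so convexity of $\ell^3$ forces the spacing to be nearly uniform in mean square.

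Mean square control suffices for the linear analysis. It makes the kernel of the $q$-th functional a phase modulation of the kernel for the disc, with a phase that is small in $H^1$. An interpolation inequality then gives diagonal dominance. The estimate is uniform, row by row, on a convex set of profiles. It can therefore be integrated along a segment, which gives uniqueness and not only infinitesimal rigidity.

Section 2 constructs the orbits and proves their equidistribution. Section 3 estimates the linearized operator. Section 4 proves the three theorems.

## 2. Symmetric periodic orbits

### 2.1. Lazutkin profiles

For $\Omega\in\mathcal S$ define $c>0$ and the Lazutkin coordinate $x$ by
$$
2\pi c^{1/3}=\int_0^{2\pi}r^{1/3}\,d\theta,\qquad x(\theta)=c^{-1/3}\int_0^\theta r^{1/3}.
$$
Write $\theta=\varphi(x)$ and $g=\varphi'$. Then
$$
r(\varphi(x))=c\,g(x)^{-3},\qquad r\,d\theta=c\,g^{-2}dx. \tag{2.1}
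$$
The pair $(c,g)$ determines $r$.

The *profile* $g$ lies in the convex set $\mathcal G$ of positive even Lipschitz functions on $\mathbb T$ that have mean $1$ and a derivative of bounded variation. For any $g\in\mathcal G$ we put $\varphi(x)=\int_0^xg$ and $\beta=\|g'\|_\infty$. We write $\|g''\|$ for the total mass of the measure $g''$. Since $g'$ and $g-1$ have mean zero,
$$
\beta\le\|g''\|,\qquad \|g-1\|_\infty\le\pi\beta. \tag{2.2}
$$
For the profile of a table, $g'=-\frac13g^2\,(\log r)'\circ\varphi$. Also $\|(\log r)'\|_\infty\le V(\Omega)$. Hence
$$
\|g''\|\le C\,V(\Omega)\qquad\text{whenever } V(\Omega)\le1. \tag{2.3}
$$

Throughout, constants depend only on an upper bound $\Lambda$ for $g$, $1/g$ and $\|g''\|$. In particular they are absolute when $\|g''\|$ is small.

### 2.2. Construction of the orbits

For $g\in\mathcal G$ and an interval $I$ of length at most $2\pi$, define the *defect*
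$$
d_g(I)=\int_Ig^{-2}dx-\Big|\int_Ie^{i\varphi}g^{-2}dx\Big|
=\min_{\psi}\int_I\big(1-\cos(\varphi-\psi)\big)g^{-2}dx. \tag{2.4}
$$
For a table, $c\,d_g(I)$ is the length of the arc minus the length of its chord. The definition does not require the curve with profile $g$ to be closed. For $g=1$ the defect of an interval of length $\ell$ is
$$
f(\ell)=\ell-2\sin(\ell/2).
$$

Let $q\ge2$ and $h=2\pi/q$. A *symmetric $q$-partition* is a nondecreasing sequence $(x_k)_{k\in\mathbb Z}$ with
$$
x_{k+q}=x_k+2\pi,\qquad x_{1-k}=-x_k.
$$
Its cells $I_k=[x_k,x_{k+1}]$ have lengths $\ell_k$ and midpoints $m_k$, and $I_{-k}=-I_k$. Sums over $k$ run over one period. The *uniform partition* is $x_k=(k-\frac12)h$, and we measure the distance to it by
$$
\delta=h^{-3}\sum_k(\ell_k-h)^2 .
$$

The symmetric $q$-partitions form a compact set. Define
$$
D_q(g)=\min\sum_kd_g(I_k)\quad(q\ge2),\qquad D_1(g)=\int_{\mathbb T}(1-\cos\varphi)g^{-2}dx .
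$$
For a table of perimeter $P$ we have
$$
c\,D_q(g)=P-M_q\quad(q\ge2),\qquad c\,D_1(g)=P. \tag{2.5}
$$
The last identity expresses that the boundary is closed.

### 2.3. The defect of an arc

Let $G$ be a positive continuous function on $[-\frac12,\frac12]$, and let $\lambda\in\mathbb R$. Put $\Gamma(t)=\int_0^tG$ and
$$
A=\int_{-1/2}^{1/2}G^{-2}dt,\qquad B=\int_{-1/2}^{1/2}G^{-2}e^{i\lambda\Gamma}dt,\qquad \Phi(G,\lambda)=\frac{A-|B|}{\lambda^2}.
$$
To an interval $I$ with length $\ell$ and midpoint $m$ we attach
$$
G(t)=\frac{g(m+\ell t)}{g(m)},\qquad \lambda=\ell g(m).
$$
A change of variables gives
$$
d_g(I)=\ell^3\,\Phi(G,\lambda). \tag{2.6}
$$
When $B\ne0$, the minimum in (2.4) is attained at $\psi=\varphi(m)+\arg B$.

**Lemma 2.1.** *There is $\eta_0>0$ such that the following hold on $\mathcal U=\{\|G-1\|_\infty<\eta_0,\ |\lambda|<4\}$.*

1. *The function $\Phi$ is smooth, with bounded derivatives up to order three, and is even in $\lambda$. Moreover $\Phi(1,\lambda)=f(\lambda)/\lambda^3$, and $\partial_G\Phi(1,\lambda)$ vanishes on odd functions.*
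2. *The real part of $B$ is bounded below by a positive constant, and $|\arg B|\le C|\lambda|\,\|G-1\|_\infty$.*

*Proof.* At $G=1$ we have $B=2\sin(\lambda/2)/\lambda$, which is real and bounded below for $|\lambda|<4$. The imaginary part $\int G^{-2}\sin(\lambda\Gamma)$ differs from its value $0$ at $G=1$ by $O(|\lambda|\,\|G-1\|_\infty)$. This proves (2) for small $\eta_0$.

For (1), write
$$
\Phi=\frac1{A+|B|}\iint G(s)^{-2}G(t)^{-2}\,\frac{1-\cos\lambda(\Gamma(s)-\Gamma(t))}{\lambda^2}\,ds\,dt .
$$
This gives smoothness and evenness in $\lambda$. Replacing $G(t)$ by $G(-t)$ conjugates $B$ and preserves $\Phi$. Hence $\partial_G\Phi(1,\lambda)$ kills odd functions. ∎

**Lemma 2.2.** *Let $I$ have length $\ell\le2\pi$, midpoint $m$ and interior $I^\circ$.*

1. *If $\|g''\|\le\varepsilon$ and $\varepsilon$ is sufficiently small, then*
$$
|d_g(I)-f(\ell)|\le C\ell^4\big(|g''|(I^\circ)+\varepsilon\ell\big).
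$$
2. *There are absolute constants $a_1,a_2,a_3$ with the following property. Let $g\in\mathcal G\cap W^{2,1}$, let $v$ be continuous on $\mathbb T$, and put $a=a_1v/g+a_2(g'/g)^2+a_3g^2$. For $\ell$ small in terms of $\Lambda$,*
$$
d_g(I)=\frac{\ell^3}{24}+\ell^5a(m)+O\Big(\ell^4\int_I|g''-v(m)|+\ell^5\int_I|g''|+\ell^6\Big).
$$
*The implied constant does not depend on $v$.*

*Proof.* Write $G(t)-1=\ell pt+E(t)$, where $p=g'(m+)/g(m)$. Then
$$
\|E\|_\infty\le C\ell\,|g''|(I^\circ),\qquad \|G-1\|_\infty\le C\beta\ell .
$$

(1) For $\ell\ge1$ the estimate follows from $g-1=O(\varepsilon)$ and $\varphi(x)-x=O(\varepsilon)$. Let $\ell\le1$. The function $t$ is odd, so Lemma 2.1 gives
$$
\Phi(G,\lambda)=\Phi(1,\lambda)+O\big(\|E\|_\infty+\varepsilon^2\ell^2\big).
$$
Evenness in $\lambda$ gives $\Phi(1,\lambda)-\Phi(1,\ell)=O(|\lambda^2-\ell^2|)=O(\varepsilon\ell^2)$. Now use (2.6).

(2) Expand $\Phi$ at $(1,0)$. Since it is even in $\lambda$,
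$$
\Phi(G,\lambda)=\tfrac1{24}+\Phi_1[G-1]+\Phi_2[G-1]+a_3\lambda^2+O(\ell^3).
$$
Here $\Phi_1$ is linear with $\Phi_1[t]=0$, and $\Phi_2$ is quadratic. We have
$$
\Phi_2[G-1]=\ell^2p^2\,\Phi_2[t]+O(\ell\|E\|_\infty).
$$
Taylor's formula also gives
$$
E(t)=\frac{\ell^2}{g(m)}\int_0^t(t-s)\,g''(m+\ell s)\,ds=\frac{\ell^2v(m)}{2g(m)}\,t^2+O\Big(\ell\int_I|g''-v(m)|\Big).
$$
The assertion follows with $a_1=\Phi_1[t^2]/2$ and $a_2=\Phi_2[t]$. ∎

### 2.4. Equidistribution of the vertices

**Proposition 2.3.**

1. *If $\|g''\|\le\varepsilon$ and $\varepsilon$ is sufficiently small, then for every $q\ge2$, every minimizing $q$-partition has $\delta\le C\varepsilon$.*
2. *Let $g_*\in\mathcal G\cap W^{2,1}$ and $\eta>0$. There are a $W^{2,1}$-ball $U$ about $g_*$ in $\mathcal G$ and an integer $N$ such that, for $g\in U$ and $q\ge N$, every minimizing $q$-partition has $\delta\le\eta$.*

*In both cases*
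$$
\lim_{q\to\infty}q^2D_q(g)=\pi^3/3. \tag{2.7}
$$

*Proof.* Let $\ell_{\max}\ge h$ be the largest cell length of a minimizing partition.

(1) We have $f''(t)=\frac12\sin(t/2)\ge c_0t$ on $[0,3\pi/2]$, and $f''\ge0$ on $[0,2\pi]$. Since $h\le\pi$, Taylor's formula gives
$$
f(\ell)-f(h)-f'(h)(\ell-h)\ge c_1(\ell+h)(\ell-h)^2\qquad(0\le\ell\le2\pi).
$$
Sum this over the cells; the linear terms add up to zero. Compare the minimizing partition with the uniform one by Lemma 2.2(1). The result is
$$
\sum_k(\ell_k+h)(\ell_k-h)^2\le C\varepsilon\,\ell_{\max}^4. \tag{2.8}
$$
If $\ell_{\max}\ge2h$, the left side is at least $\ell_{\max}^3/4$. This is impossible for small $\varepsilon$, because $\ell_{\max}\le2\pi$. Thus $\ell_{\max}\le2h$, and (2.8) gives $\delta\le C\varepsilon$.

(2) It suffices to show that $\delta\to0$ along any sequences $g_n\to g_*$ in $W^{2,1}$ and $q_n\to\infty$, for any choice of minimizers. We suppress the index $n$.

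Changing variables in (2.4) gives
$$
d_g(I)\ge\Lambda^{-3}f(|\varphi(I)|)\ge c_2|I|^3 .
$$
The uniform partition gives $D_q=O(h^2)$. Hence $\ell_{\max}\to0$, and Lemma 2.2(2) applies to every cell. We shall use the identity
$$
\sum_k\ell_k^3-qh^3=\sum_k(\ell_k+2h)(\ell_k-h)^2. \tag{2.9}
$$

First take $v=0$. Comparison with the uniform partition bounds (2.9) by $C\ell_{\max}^4$. Since $\ell_{\max}\to0$, the argument after (2.8) gives $\ell_{\max}\le2h$ and $\delta=O(1)$. In particular $\ell_k=h(1+O(h^{1/2}))$ uniformly in $k$.

Now fix any continuous $v$, and let $a_*$ be the function $a$ associated with $g_*$ and $v$. Convergence in $W^{2,1}$ implies convergence in $C^1$. So for both the minimizing and the uniform partition,
$$
\sum_kd_g(I_k)=\frac1{24}\sum_k\ell_k^3+h^4\int_{\mathbb T}a_*+O\big(h^4\|g_*''-v\|_{L^1}\big)+o(h^4).
$$
Subtract the two formulas and use (2.9). This gives $\limsup\delta\le C\|g_*''-v\|_{L^1}$. Continuous functions are dense in $L^1$, so $\delta\to0$.

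In both cases the estimates above yield $D_q=qh^3/24+O(h^4)$, which proves (2.7). ∎

We call $(g,q)$ *admissible* if it falls under Proposition 2.3, with $\varepsilon$ sufficiently small in case (1), or with $\eta$ sufficiently small and $N$ sufficiently large in case (2).

For an admissible pair and a minimizing partition, we have $\delta\le1$ and
$$
|\ell_k-h|\le\delta^{1/2}h^{3/2}\le h/10 .
$$
The pair $(G,\lambda)$ of every cell then lies in $\mathcal U$. By Lemma 2.1(2), the minimizing angle $\psi_k$ of the cell $I_k$ satisfies
$$
|\psi_k-\varphi(m_k)|\le C\beta h^2. \tag{2.10}
$$
The number $\beta h$ is small in both cases. Hence $\psi_k$ lies in the interior of $\varphi(I_k)$, at distance less than $\pi$ from its endpoints.

**Lemma 2.4.** *For an admissible pair, every minimizing partition satisfies*
$$
\varphi(x_k)-\psi_{k-1}=\psi_k-\varphi(x_k)\qquad\text{for all }k .
$$
*If $g$ is the profile of a table $\Omega$, then $M_q(\Omega)\in\mathcal L(\Omega)$.*

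*Proof.* All cells have positive length, so no $x_k$ lies in $2\pi\mathbb Z$. If $x_k\equiv\pi$ modulo $2\pi$, the identity holds by symmetry. Otherwise we may move $x_k$ and $-x_k$ in opposite directions. By (2.4), stationarity gives
$$
\cos(\varphi(x_k)-\psi_{k-1})=\cos(\psi_k-\varphi(x_k)).
$$
Both angles lie in $(0,\pi)$, so they are equal.

For a table, the $k$-th chord has direction $ie^{i\psi_k}$, and the tangent at the $k$-th vertex has direction $ie^{i\varphi(x_k)}$. The identity is therefore the law of reflection. ∎

## 3. The linearized isospectral operator

### 3.1. Function spaces

Fix $\sigma=4/5$ and $\alpha=1-\sigma=1/5$. For an odd Lipschitz function $w=\sum_{j\ge1}w_j\sin jx$ on $\mathbb T$, and for $F\in H^1(\mathbb T)$, put
$$
\|w\|_*=\sup_{j\ge1}j^\sigma|w_j|,\qquad [F]=\sum_{j\in\mathbb Z}|j|^\alpha|\widehat F(j)| .
$$
Both are finite. For even $F$, Parseval's identity gives
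$$
\Big|\int_{\mathbb T}Fw'\,dx\Big|\le\pi[F]\,\|w\|_*. \tag{3.1}
$$

**Lemma 3.1.** *Let $F\in H^1(\mathbb T)$.*

1. *For $b\in\{0,\alpha\}$,*
$$
\sum_{j\ne0}|j|^b|\widehat F(j)|\le C\|F\|_2^{1/2-b}\|F'\|_2^{1/2+b}.
$$
2. *If $F$ is even and Lipschitz, then $\|Fw\|_*\le C\|F\|_{H^1}\|w\|_*$.*

*Proof.* (1) This is Carlson's inequality. We may assume that $F$ is nonzero and has mean zero. Split the sum at $J=\|F'\|_2/\|F\|_2\ge1$. The Cauchy–Schwarz inequality bounds the two parts by $CJ^{b+1/2}\|F\|_2$ and $CJ^{b-1/2}\|F'\|_2$.

(2) For $j\ge1$, write $\widehat{Fw}(j)=\sum_l\widehat F(j-l)\widehat w(l)$. The terms with $|l|\ge j/2$ contribute at most $Cj^{-\sigma}\|w\|_*\|\widehat F\|_{\ell^1}$. Since $2\sigma>1$, the Cauchy–Schwarz inequality bounds the other terms by
$$
C\|w\|_*\Big(\sum_{|k|\ge j/2}|\widehat F(k)|^2\Big)^{1/2}\le Cj^{-1}\|w\|_*\|F'\|_2 . \qquad∎
$$

### 3.2. Linear functionals associated with the orbits

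Fix a minimizing partition for an admissible pair $(g,q)$. Define
$$
K=1-\cos(\varphi-\psi_k)\ \text{ on } I_k,\qquad W=K/g^2 .
$$
By Lemma 2.4, $K$ is continuous. Thus $K$ and $W$ are even Lipschitz functions on $\mathbb T$.

When $\|g''\|$ is small, we also call $(g,1)$ admissible. In that case we put $K=1-\cos\varphi$, $W=K/g^2$ and $\delta=0$.

**Lemma 3.2.** *Let $g_t=(1-t)g_0+tg_1$ and $\xi=\varphi_1-\varphi_0$. Suppose that $(g_t,q)$ is admissible for $0\le t\le1$. Then $t\mapsto D_q(g_t)$ is Lipschitz. At every interior point of differentiability,*
$$
\frac d{dt}D_q(g_t)=-3\int_{\mathbb T}W\,\Big(\frac{\xi}{g_t}\Big)'dx,
$$
*where $W$ is formed from any minimizing partition for $g_t$.*

*Proof.* The function $\xi$ is odd and periodic. By (2.4), $D_q(g_t)$ is the minimum over partitions and angles of
$$
\sum_k\int_{I_k}\big(1-\cos(\varphi_t-\psi_k)\big)g_t^{-2}dx .
$$
These expressions are smooth in $t$, with uniformly bounded derivatives, so their minimum is Lipschitz. The expression belonging to a minimizer touches $D_q(g_t)$ from above. Hence it has the same derivative wherever the latter exists. For $q=1$ we differentiate the definition directly.

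Write $g=g_t$. Since $K'=g\sin(\varphi_t-\psi_k)$ on $I_k$, the derivative is
$$
\int_{\mathbb T}\big(K'\xi g^{-3}-2K\xi'g^{-3}\big)dx=-3\int_{\mathbb T}K\big(\xi'g^{-3}-\xi g'g^{-4}\big)dx .
$$
The integration by parts has no boundary terms because $K$ is continuous. The last bracket equals $g^{-2}(\xi/g)'$. ∎

### 3.3. The operator of the disc

For $g=1$ the kernel is
$$
W^0_q(x)=1-\cos\operatorname{dist}(x,h\mathbb Z)=\sum_{s\in\mathbb Z}\omega_{q,s}e^{isqx}.
$$
Direct integration gives
$$
\omega_{q,s}=(-1)^s\,\frac{(q/\pi)\sin(\pi/q)}{s^2q^2-1}\qquad(q\ge2,\ s\ne0).
$$
For $q=1$ we have $\omega_{1,\pm1}=-\frac12$, and $\omega_{1,s}=0$ for $|s|\ge2$. In all cases,
$$
C^{-1}q^{-2}\le|\omega_{q,1}|\le Cq^{-2},\qquad |\omega_{q,s}|\le s^{-2}|\omega_{q,1}|\quad(s\neq0). \tag{3.2}
$$

We normalize the rows of the linearized operator, and those of the operator of the disc, by
$$
L_qw=\frac1{2\pi q\,\omega_{q,1}}\int_{\mathbb T}Ww'\,dx,\qquad T_qw=\frac1{2\pi q\,\omega_{q,1}}\int_{\mathbb T}W_q^0w'\,dx .
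$$
Then $T_qw=\sum_{s\ge1}s\,(\omega_{q,s}/\omega_{q,1})\,w_{sq}$. By (3.2),
$$
q^\sigma|T_qw-w_q|\le\|w\|_*\sum_{s\ge2}s^{-9/5}\le\frac9{10}\|w\|_*. \tag{3.3}
$$
For the last step, convexity bounds the sum by $2^{-9/5}+\int_{5/2}^\infty t^{-9/5}dt<0.89$.

### 3.4. Diagonal dominance

**Proposition 3.3.** *For every admissible pair and every minimizing partition,*
$$
q^\sigma|L_qw-w_q|\le\Big(\frac9{10}+C\delta^{1/4}+C\beta q^{-1/2}\Big)\|w\|_* .
$$

*Proof.* By (3.1)–(3.3), it suffices to prove
$$
[W-W_q^0]\le Cq^{\alpha-2}\big(\delta^{1/4}+\beta q^{-1/2}\big). \tag{3.4}
$$
For $q=1$, both $W-W_1^0$ and its derivative are $O(\beta)$, and Lemma 3.1(1) applies.

Let $q\ge2$. Let $\chi$ be the increasing map that is affine on each cell and sends $x_k$ to $(k-\frac12)h$. We split
$$
W-W^0_q=\big(W^0_q\circ\chi-W^0_q\big)+R,\qquad R=W-W_q^0\circ\chi .
$$

*The phase modulation.* The function $y(x)=q(\chi(x)-x)$ is odd and periodic, and
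$$
\|y'\|_2^2=q^2\sum_k\frac{(h-\ell_k)^2}{\ell_k}\le8\pi^2\delta .
$$
Hence $\|y\|_\infty\le C\delta^{1/2}$. For $s\ne0$, the function $F_s=e^{isy}-1$ therefore satisfies
$$
\|F_s\|_2\le C\min(1,|s|\delta^{1/2}),\qquad\|F_s'\|_2\le C|s|\delta^{1/2}.
$$
Lemma 3.1(1) gives
$$
\sum_j|\widehat F_s(j)|\le C(|s|\delta^{1/2})^{1/2},\qquad [F_s]\le C(|s|\delta^{1/2})^{1/2+\alpha}.
$$
Using $|sq+j|^\alpha\le|sq|^\alpha+|j|^\alpha$ and $\delta\le1$, we obtain
$$
[e^{isqx}F_s]\le Cq^\alpha|s|^{1/2+\alpha}\delta^{1/4}.
$$
Now $W^0_q\circ\chi-W^0_q=\sum_{s\ne0}\omega_{q,s}e^{isqx}F_s$. Since $\alpha<\frac12$, (3.2) yields
$$
[W^0_q\circ\chi-W^0_q]\le Cq^{\alpha-2}\delta^{1/4}\sum_{s\ge1}s^{\alpha-3/2}\le Cq^{\alpha-2}\delta^{1/4}. \tag{3.5}
$$

*The remainder.* On $I_k$ put $z=x-m_k$ and $\bar g=g(m_k)$. By (2.10),
$$
\varphi-\psi_k=\bar gz+O(\beta h^2),\qquad g=\bar g+O(\beta h).
$$
We have $W'=g^{-1}\sin(\varphi-\psi_k)-2Kg'g^{-3}$ and $K=O(h^2)$. It follows that
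$$
W=\frac{1-\cos\bar gz}{\bar g^2}+O(\beta h^3),\qquad W'=\frac{\sin\bar gz}{\bar g}+O(\beta h^2).
$$
The derivatives of the two main terms with respect to $\bar g$ are $O(z^4)$ and $O(|z|^3)$. By (2.2), we may replace $\bar g$ by $1$ without changing the error terms.

On the other hand, $W^0_q\circ\chi=1-\cos(hz/\ell_k)$ on $I_k$. Thus
$$
W^0_q\circ\chi=1-\cos z+O(h|\ell_k-h|),\qquad (W^0_q\circ\chi)'=\sin z+O(|\ell_k-h|).
$$
Consequently, on $I_k$,
$$
h^{-1}|R|+|R'|\le C\big(\beta h^2+|\ell_k-h|\big).
$$
The function $R$ is continuous. Squaring and summing over the cells gives
$$
h^{-1}\|R\|_2+\|R'\|_2\le C(\beta+\delta^{1/2})h^2 .
$$
Lemma 3.1(1) now yields $[R]\le C(\beta+\delta^{1/2})\,q^{\alpha-5/2}$. Together with (3.5), this proves (3.4). ∎

## 4. Uniqueness and rigidity

### 4.1. The size of the length spectrum

The usual form of Sard's theorem needs more smoothness than we have, so we argue directly.

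**Lemma 4.1.** *For $\Omega\in\mathcal S$, the set $\mathcal L(\Omega)$ has Lebesgue measure zero.*

*Proof.* The curvature is Lipschitz, so the arclength parametrization $\gamma$ is $C^{2,1}$. Orbits of period $p$ are critical points of
$$
\mathcal A(s_1,\dots,s_p)=\sum_{i\bmod p}|\gamma(s_{i+1})-\gamma(s_i)| .
$$
This function is locally $C^{2,1}$ on the open set where consecutive vertices are distinct.

The mixed derivative of a chord length with respect to its two endpoints is nonzero, because chords are transversal to the boundary. Hence the equations $\partial_i\mathcal A=0$, for $2\le i\le p-1$, locally express $s_3,\dots,s_p$ as Lipschitz functions of $(s_1,s_2)$. So a small neighbourhood of a critical point contains a part of the critical set that can be covered, for every small $\eta$, by $O(\eta^{-2})$ sets of diameter $O(\eta)$.

For critical points $u,u'$ in this neighbourhood, the trapezoid rule gives
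$$
\mathcal A(u')-\mathcal A(u)=\tfrac12\big(\nabla\mathcal A(u)+\nabla\mathcal A(u')\big)\cdot(u'-u)+O(|u'-u|^3)=O(|u'-u|^3).
$$
The corresponding critical values therefore have outer measure $O(\eta)$, hence measure zero. Countably many such neighbourhoods account for all periodic orbits. ∎

### 4.2. Tables near the disc

**Theorem 4.2.** *There are absolute constants $\varepsilon_0,C>0$ such that, whenever $g_0,g_1\in\mathcal G$ and $\|g_0''\|,\|g_1''\|\le\varepsilon_0$,*
$$
\|\varphi_1-\varphi_0\|_*\le C\sup_{q\ge1}q^{9/5}\,|D_q(g_1)-D_q(g_0)| .
$$

*Proof.* Let $g_t$ and $\xi$ be as in Lemma 3.2. Then $\|g_t''\|\le\varepsilon_0$, so $(g_t,q)$ is admissible for all $t$ and all $q\ge1$. Moreover $\delta\le C\varepsilon_0$ and $\beta\le\varepsilon_0$.

Put $w^t=\xi/g_t$. By Lemma 3.1(2), $\|w^t-\xi\|_*\le C\varepsilon_0\|\xi\|_*$. Let $L_q^t$ be the functional associated with a minimizing partition for $g_t$. For small $\varepsilon_0$, Proposition 3.3 gives
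$$
q^\sigma|L^t_qw^t-\xi_q|\le\tfrac{19}{20}\|\xi\|_* .
$$
By Lemma 3.2, $\frac d{dt}D_q(g_t)=-6\pi q\,\omega_{q,1}L_q^tw^t$ for almost every $t$. Integration in $t$ yields
$$
q^\sigma\left|\frac{D_q(g_1)-D_q(g_0)}{6\pi q\,\omega_{q,1}}+\xi_q\right|\le\tfrac{19}{20}\|\xi\|_*. \tag{4.1}
$$
Take the supremum over $q$. Since $\|\xi\|_*$ is finite, the right side can be absorbed, and (3.2) completes the proof. ∎

*Proof of Theorem 1.2.* By (2.3), we can choose $\varepsilon$ so that every table in $\mathcal S_\varepsilon$ has $\|g''\|\le\varepsilon_0$. The first assertion is then Lemma 2.4.

By (2.5) and (2.7), the sequence $(M_q)$ determines
$$
P=\lim_{q\to\infty}M_q,\qquad c=\frac3{\pi^3}\lim_{q\to\infty}q^2(P-M_q). \tag{4.2}
$$
By (2.5) it then determines $D_q(g)$ for every $q\ge1$. Theorem 4.2 shows that these numbers determine $g$, and (2.1) recovers $r$. ∎

*Proof of Theorem 1.1.* Among strictly convex bodies, the boundary point with a given outer normal depends continuously on the normal and on the body, in the Hausdorff metric. Hence $\tau\mapsto M_q(\Omega_\tau)$ is continuous, being a maximum over a compact set of normal angles.

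By Theorem 1.2 its values lie in $\mathcal L(\Omega_\tau)=\mathcal L(\Omega_0)$. This set contains no interval, by Lemma 4.1. So each $M_q(\Omega_\tau)$ is constant, and Theorem 1.2 applies. ∎

### 4.3. Tables far from the disc

*Proof of Theorem 1.3.* Let $g_*$ be the profile of $\Omega_*$. The map $r\mapsto g=c^{1/3}r^{-1/3}\circ\varphi$ is continuous in $W^{2,1}$. Indeed, $\varphi$ varies continuously in $C^2$, and the composition of an $L^1$ function with a diffeomorphism is continuous in $L^1$ as the diffeomorphism varies in $C^1$.

Choose $U$ and $N$ in Proposition 2.3(2) so that the factor in Proposition 3.3 is at most $0.92$ for all $g\in U$ and $q\ge N$. Let $\mathcal V$ consist of the tables in $\mathcal S^1$ whose profiles lie in $U$. Map each such table to the first $N$ sine coefficients of $(\varphi(x)-x)/g_*(x)$. This map is continuous.

Suppose that $\Omega_0,\Omega_1$ have the same image and lie in a connected subset of $\mathcal V$ with constant length spectrum. By Lemmas 2.4 and 4.1, each $M_q$ with $q\ge N$ is constant on that subset. By (4.2), the two tables have the same $P$ and $c$. Hence $D_q(g_0)=D_q(g_1)$ for $q\ge N$.

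Put $w=(\varphi_1-\varphi_0)/g_*$, so that $w_j=0$ for $j\le N$. The segment $g_t$ lies in $U$. With $w^t=(\varphi_1-\varphi_0)/g_t$, Lemma 3.1(2) gives
$$
\|w^t-w\|_*\le C\,\|g_*/g_t-1\|_{H^1}\,\|w\|_*\le\tfrac1{100}\|w\|_*,
$$
provided $U$ was chosen small enough. The argument leading to (4.1) now gives
$$
q^\sigma|w_q|\le\tfrac{19}{20}\|w\|_*\qquad(q\ge N).
$$
The lower coefficients vanish, so $w=0$. Thus $g_0=g_1$, and the two tables coincide up to translation. ∎
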